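\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BG}{\mathbb{G}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\GL}{\mathrm{GL}}

\begin{document}

\title[Non-algebraizable bundles on projective varieties]{Stably trivial vector bundles without algebraic structure on projective varieties}
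\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study which topological vector bundles on a smooth complex projective variety are algebraic. In dimension at most three it is known that these are exactly the bundles with algebraic Chern classes. The main result is that this fails in dimension four, even for stably trivial bundles of rank two. More generally, we find stably trivial bundles without algebraic structure in rank $r$ and dimension $n$ whenever $2\le r\le n-2$. There are examples on rational varieties and on very general abelian varieties.

For the proof we show that an algebraic structure forces a secondary invariant of the bundle to vanish on a Zariski open set. We also use the Fourier--Mukai transform to determine the stably algebraic bundles on a very general principally polarized abelian variety of dimension four or five. As a consequence, algebraicity of the Chern classes is insufficient in every rank $r\ge2$ and every dimension $n\ge4$.
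\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}
Let $X$ be a smooth complex projective variety of dimension $n$. A topological complex vector bundle $V$ on $X$ is \emph{algebraizable} if it underlies an algebraic, or equivalently a holomorphic, vector bundle. In this case the Chern classes
\[ c_k(V)\in H^{2k}(X,\BZ) \]
are algebraic, that is, they are integral combinations of classes of subvarieties. A classical question asks for the converse:
\emph{Is every topological vector bundle on $X$ with algebraic Chern classes algebraizable?}

For line bundles the answer is yes. It is also yes on surfaces by Schwarzenberger \cite{Sch}, in rank two on $\BP^3$ by Atiyah and Rees \cite{AR}, and on all projective threefolds by B\u{a}nic\u{a} and Putinar \cite{BP}. For smooth \emph{affine} varieties, Asok, Fasel and Hopkins \cite{AFH} found a counterexample of rank two and dimension four. Their obstruction is defined by Steenrod operations on Chow groups, and to apply it one has to control all lifts of the Chern classes to the Chow ring. We know of no projective counterexample in the literature. We refer to \cite{AF, AFH} for the history of the problem.

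Here we determine all ranks and dimensions in which the answer is yes for every projective variety (Corollary~\ref{cor:main}). The first counterexamples occur in rank two and dimension four. They can be chosen stably trivial, so they are detected neither by Chern classes nor by complex $K$-theory.

\subsection{Stably trivial bundles}
The sphere $S^{2r+1}\subset\BC^{r+1}$ carries a bundle $V_r$ of rank $r$, whose fiber at $x$ is the hermitian complement $x^{\perp}$. The sum of $V_r$ and a trivial line bundle is trivial.

Let $Z$ be a smooth projective variety of dimension $r-1\ge 1$, and fix a map $q\colon Z\to S^{2r-2}$ of degree one. For a space $Y$ and a continuous map $g\colon Y\to S^3$ consider the composition
\[ f_g\colon Z\times Y\xrightarrow{q\times g}S^{2r-2}\times S^3\longrightarrow S^{2r-2}\wedge S^3=S^{2r+1}. \]
We obtain a stably trivial bundle of rank $r$ and a cohomology class,
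\begin{equation}\label{def:V}
V(g):=f_g^{\ast}V_r,\qquad y(g):=g^{\ast}[S^3]\in H^3(Y,\BZ).
\end{equation}
If $Y$ is a variety, we say that a class $y\in H^3(Y,\BZ)$ is \emph{generically non-zero modulo $r$} if its image in $H^3(Y^{\circ},\BZ/r)$ is non-zero for every non-empty Zariski open subset $Y^{\circ}\subset Y$.

The following criterion is established in Section~\ref{subsec:criterion}.

\begin{thm}\label{thm:criterion}
Let $r\ge2$. Assume that $Z=\BP^{r-1}$, or that $r=2$ and $Z$ is any smooth projective curve. Let $Y$ be a smooth projective threefold and let $g\colon Y\to S^3$ be a continuous map such that $y(g)$ is generically non-zero modulo $r$. Then the bundle $V(g)$ on $Z\times Y$ is not algebraizable.
\end{thm}

By an argument of Gabber \cite{Gab}, suitable maps $g$ exist on products of three elliptic curves. This gives our main result.

\begin{thm}\label{thm:main}
Let $2\le r\le n-2$, and let $E$ be an elliptic curve with transcendental $j$-invariant. Then the $n$-fold
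\[ \BP^{r-1}\times E^3\times\BP^{n-r-2} \]
carries a stably trivial topological vector bundle of rank $r$ which is not algebraizable.
\end{thm}

The simplest case is a rank two bundle on $\BP^1\times E^3$. A fourfold of this form defined over $\BQ$ is given in Example~\ref{ex:Q}.

A stably trivial bundle of rank $r=1$ or $r\ge n$ on an $n$-fold is trivial. For stably trivial bundles the only case we leave open is therefore $r=n-1$ with $n\ge4$.

\subsection{Further examples}
The phenomenon is not special to elliptic curves or to products.

\begin{thm}\label{thm:examples}
In each of the following cases $X$ carries a stably trivial topological vector bundle of rank $r$ which is not algebraizable.
\begin{enumerate}
\item[(i)] $X=\BP^{r-1}\times Y$, where $Y$ is any smooth projective threefold with $H^0(Y,\Omega^3_Y)\neq0$ and $r$ is a prime which is sufficiently large in terms of $Y$.
\item[(ii)] $r\ge3$ is odd and $X$ is a suitable smooth projective rational variety of dimension $r+3$.
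\item[(iii)] $r=2$ and $X$ is a very general principally polarized abelian variety of dimension at least $4$.
\end{enumerate}
\end{thm}

Our method needs cohomology in odd degree. It says nothing about bundles on $\BP^n$, such as those constructed by Rees \cite{Rees}.

\subsection{Principally polarized abelian varieties}
To treat bundles of large rank we need an obstruction which survives stabilization. We call $V$ \emph{stably algebraizable} if its sum with some trivial bundle is algebraizable.

Let $(A,\theta)$ be a very general principally polarized abelian variety of dimension $n$, and set $\theta_k=\theta^k/k!$. If $V$ has algebraic Chern classes, then
\begin{equation}\label{eq:ch}
\ch(V)=\sum_{k=0}^n v_k\theta_k,\qquad v_k\in\BZ.
\end{equation}
Engel, de Gaay Fortman and Schreieder \cite{EGFS} showed that the integral Hodge conjecture fails for $A$ if $n\ge4$. In Section~\ref{sec:ppav} we combine their theorem with the invariance of algebraic $K$-theory under the Fourier--Mukai transform.

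\begin{thm}\label{thm:ppav}
Let $n\ge4$ and let $V$ be a topological vector bundle on $A$ with Chern character \eqref{eq:ch}.
\begin{enumerate}
\item[(i)] If $V$ is stably algebraizable, then
\begin{equation}\label{eq:cong}
v_1\equiv v_2\equiv\cdots\equiv v_{n-1}\pmod 2.
\end{equation}
\item[(ii)] Suppose that $n\in\{4,5\}$. Then $V$ is stably algebraizable if and only if \eqref{eq:cong} holds, while the Chern classes of $V$ are algebraic if and only if $v_1\equiv v_2\pmod2$.
\end{enumerate}
\end{thm}

For example, if $n=4$ there is a topological bundle of each rank $r\ge3$ with total Chern class $1+\theta^3$, and none of these bundles is algebraizable. We arrive at the following answer to the question above.

\begin{cor}\label{cor:main}
Let $r,n\ge1$. The following are equivalent.
\begin{enumerate}
\item[(a)] On every smooth projective $n$-fold, every topological vector bundle of rank $r$ with algebraic Chern classes is algebraizable.
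\item[(b)] $r=1$ or $n\le3$.
\end{enumerate}
\end{cor}

The results of \cite{EGFS} enter only in Theorem~\ref{thm:ppav} and, through it, in Corollary~\ref{cor:main}. The Fourier--Mukai transform was applied to the integral Hodge conjecture earlier by Beckmann and de Gaay Fortman \cite{BGF}.

\subsection{Idea of the proof of Theorem~\ref{thm:criterion}}
Consider the case $Z=\BP^1$. An algebraic bundle on $\BP^1\times Y$ splits over the generic point of $Y$. It is therefore pulled back from $\BP^1$ over some Zariski open subset of $Y$. The bundle $V(g)$, viewed as a family of bundles on $\BP^1$, is instead twisted by the generator of $\pi_4(\SU(2))=\BZ/2$ along the class $y(g)$. This twist cannot be removed by shrinking $Y$.

In general we prove two statements.
\begin{enumerate}
\item[(i)] If $V(g)$ is algebraizable, then it is topologically trivial on $Z\times Y^{\circ}$ for some non-empty affine open subset $Y^{\circ}\subset Y$.
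\item[(ii)] If $V(g)$ is trivial on $Z\times Y^{\circ}$ with $Y^{\circ}$ affine, then $y(g)$ is divisible by $r$ in $H^3(Y^{\circ},\BZ)$.
\end{enumerate}
The first uses that $r>\dim Z$. The second is a version of the divisibility argument behind Bott's computation of $\pi_{2r}(\U(r))$, see \cite{Bott}.

\subsection{Plan of the paper}
Section~\ref{sec:top} contains the topological statement (ii). Section~\ref{sec:alg} contains the algebraic statement (i) and the proof of Theorem~\ref{thm:criterion}. Theorems~\ref{thm:main} and~\ref{thm:examples} are deduced in Section~\ref{sec:examples}. Theorem~\ref{thm:ppav} and Corollary~\ref{cor:main} are proved in Section~\ref{sec:ppav}.

\subsection{Conventions}
Varieties are irreducible, and are defined over $\BC$ unless another field is named. Cohomology and topological bundles refer to the analytic topology. We write $K^0,K^1$ for topological complex $K$-theory and $K_0$ for the Grothendieck group of algebraic vector bundles. For a closed connected oriented manifold $M$, the generator of its top cohomology is denoted by $[M]$.

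\section{Bundles pulled back from spheres}\label{sec:top}

\subsection{The odd Chern class}
Let $x\in H^{2r+1}(\U,\BZ)$ be the cohomology suspension of the universal Chern class $c_{r+1}$, where $\U=\bigcup_s\U(s)$. For a finite CW complex $W$, pulling back $x$ defines a natural map
\[ x\colon K^1(W)=[W,\U]\to H^{2r+1}(W,\BZ). \]
We use three standard properties, see \cite{MT}.
\begin{enumerate}
\item[(a)] The class $x$ is primitive, so this map is additive.
\item[(b)] In rational cohomology, $x(\xi)$ is $\pm r!$ times the component of degree $2r+1$ of $\ch(\xi)$.
\item[(c)] Up to sign, the restriction of $x$ to $\U(r+1)$ is the pullback of $[S^{2r+1}]$ under the map which sends a matrix to its last column.
\end{enumerate}

In the rest of this section $Z$ is a smooth projective variety of dimension $r-1\ge1$ with torsion-free cohomology, and $W$ is a connected finite CW complex of dimension at most $3$.

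\begin{lem}\label{lem:div}
For every $\xi\in K^1(Z\times W)$, the class $x(\xi)$ is divisible by $r$ in $H^{2r+1}(Z\times W,\BZ)$.
\end{lem}

\begin{proof}
We first note that the group $K^{\ast}(W)$ is generated by classes pulled back from the spheres $S^j$ with $1\le j\le3$. Indeed, $K^0(W)$ is generated by line bundles, and these are pulled back from $\BP^1=S^2$ by cellular approximation. A map $W\to\U$ is the product of a map to $\U(1)=S^1$ and a map to $\SU$. The latter can be deformed into $\SU(2)=S^3$, because $\SU(2)\to\SU$ is $4$-connected.

Since $K^{\ast}(Z)$ is torsion-free, the K\"unneth formula gives
\[ K^{\ast}(Z\times W)=K^{\ast}(Z)\otimes K^{\ast}(W). \]
By (a) and naturality we may therefore assume that $W=S^j$. If $j<3$, then $H^{2r+1}(Z\times S^j,\BZ)=0$. If $j=3$, this group is $\BZ$, so we can compute with (b). Classes pulled back from $Z$ contribute zero. For $a\in K^0(Z)$ and a generator $\beta$ of $K^1(S^3)$ we get
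\[ x(a\boxtimes\beta)=\pm\, r\cdot\big((r-1)!\,\ch_{r-1}(a)\big)\times[S^3]. \]
The class $(r-1)!\,\ch_{r-1}(a)$ is an integral polynomial in the Chern classes of $a$. Hence the right hand side is divisible by $r$.
\end{proof}

\subsection{An obstruction to triviality}

\begin{prop}\label{prop:top}
Let $g\colon W\to S^3$ be continuous. If the bundle $V(g)$ on $Z\times W$ is trivial, then $y(g)$ is divisible by $r$ in $H^3(W,\BZ)$.
\end{prop}

\begin{proof}
Choose a unitary frame of $V(g)\subset\BC^{r+1}$. Appending the unit vector $f_g$ gives a map $\xi\colon Z\times W\to\U(r+1)$ with last column $f_g$. By (c),
\[ x(\xi)=\pm f_g^{\ast}[S^{2r+1}]=\pm[Z]\times y(g). \]
This class is divisible by $r$ by Lemma~\ref{lem:div}. The claim follows by taking the slant product with the fundamental homology class of $Z$.
\end{proof}

By the theorem of Andreotti and Frankel, a smooth affine threefold has the homotopy type of a finite CW complex of dimension at most $3$. Proposition~\ref{prop:top} therefore also holds when $W$ is such a threefold.

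\section{Generic triviality of algebraic bundles}\label{sec:alg}

\subsection{Rank two}

\begin{lem}\label{lem:ranktwo}
Let $X$ be a smooth projective variety, and let $\CF$ be an algebraic vector bundle of rank two with $c_1(\CF)=0$ in $H^2(X,\BZ)$. Then there is a Zariski closed subset $T\subset X$ of codimension at least two such that $\CF$ is topologically trivial on $X\setminus T$.
\end{lem}

\begin{proof}
Choose a very ample line bundle $L$ such that $\CF\otimes L$ is globally generated. Let $T$ be the union of the zero locus of a general section of $\CF\otimes L$ and the common zero locus of two general sections of $L$. It has codimension at least two. On $X\setminus T$ we have exact sequences
\[ 0\to L^{-1}\to\CF\to L\otimes\det\CF\to0,\qquad 0\to L^{-1}\to\CO^{\oplus2}\to L\to0. \]
Both split topologically, and $\det\CF$ is topologically trivial. Hence $\CF\cong L^{-1}\oplus L\cong\CO^{\oplus2}$ as topological bundles on $X\setminus T$.
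\end{proof}

\subsection{Higher rank}
Let $F$ be a field of characteristic zero, and let $[-,-]_{\BA^1}$ denote morphisms in the $\BA^1$-homotopy category over $F$. We use the following results of Morel \cite{Mor}. For the first one see also \cite{AHW}.
\begin{enumerate}
\item[(M1)] For a smooth affine $F$-scheme $J$, the set $[J,B\GL_s]_{\BA^1}$ is the set of isomorphism classes of vector bundles of rank $s$ on $J$.
\item[(M2)] There is an $\BA^1$-fiber sequence $\BA^{s+1}\setminus0\to B\GL_s\to B\GL_{s+1}$.
\item[(M3)] The homotopy sheaves $\pi_i^{\BA^1}(\BA^{s+1}\setminus0)$ are trivial for $i\le s-1$.
\end{enumerate}

\begin{lem}\label{lem:higher}
Let $Y$ be a smooth variety, let $r\ge2$, and let $\CF$ be an algebraic vector bundle of rank $r$ on $\BP^{r-1}\times Y$ whose Chern classes vanish in cohomology. Then $\CF$ is topologically trivial on $\BP^{r-1}\times Y^{\circ}$ for some non-empty Zariski open subset $Y^{\circ}\subset Y$.
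\end{lem}

\begin{proof}
Let $F=\BC(Y)$. By flatness and Riemann--Roch, the generic fiber $\CF_F$ has the same Hilbert polynomial as $\CO^{\oplus r}$. Hence $[\CF_F]=[\CO^{\oplus r}]$ in $K_0(\BP_F^{r-1})$.

Let $J$ be the affine variety of idempotent $r\times r$ matrices of rank one. Taking the image defines a Zariski locally trivial bundle of affine spaces $\rho\colon J\to\BP^{r-1}$. Since $J_F$ is affine, $\rho^{\ast}\CF_F$ is stably free. We claim that it is free.

Let $s\ge r$. The map $\rho$ is an $\BA^1$-weak equivalence, and the Nisnevich cohomological dimension of $\BP_F^{r-1}$ is at most $r-1\le s-1$. By (M3) and obstruction theory, the set
\[ [J_F,\BA^{s+1}\setminus0]_{\BA^1}=[\BP^{r-1}_F,\BA^{s+1}\setminus0]_{\BA^1} \]
has one element. By (M1) and (M2), a bundle $P$ of rank $s$ on $J_F$ is therefore free as soon as $P\oplus\CO$ is free. The claim follows by descending induction on $s$.

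A trivialization of $\rho^{\ast}\CF_F$ extends to $J\times Y^{\circ}$ for some non-empty open subset $Y^{\circ}$. The projection $J\times Y^{\circ}\to\BP^{r-1}\times Y^{\circ}$ is a homotopy equivalence, so $\CF$ is topologically trivial on the target.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:criterion}}\label{subsec:criterion}
Suppose that $V(g)$ underlies an algebraic bundle $\CF$. The Chern classes of $\CF$ vanish in integral cohomology, because $V(g)$ is stably trivial.

We claim that $V(g)$ is trivial on $Z\times Y^{\circ}$ for some non-empty Zariski open subset $Y^{\circ}\subset Y$. For $Z=\BP^{r-1}$ this is Lemma~\ref{lem:higher}. If $Z$ is a curve and $r=2$, the set $T\subset Z\times Y$ of Lemma~\ref{lem:ranktwo} has dimension at most two. We can then take for $Y^{\circ}$ the complement of its image in the threefold $Y$.

After shrinking we may assume that $Y^{\circ}$ is affine. By Proposition~\ref{prop:top} the class $y(g)$ maps to zero in $H^3(Y^{\circ},\BZ/r)$. This contradicts our assumption. \qed

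\section{Construction of the examples}\label{sec:examples}

\subsection{Cubes of elliptic curves}
The following lemma is known, and the degeneration argument is due to Gabber \cite{Gab}. We include the proof.

\begin{lem}\label{lem:gabber}
Let $E$ be an elliptic curve with transcendental $j$-invariant and let $r\ge2$. There is a continuous map $g\colon E^3\to S^3$ such that $y(g)$ is generically non-zero modulo $r$.
\end{lem}

\begin{proof}
We first work in \'etale cohomology and identify $\mu_r$ with $\BZ/r$. Let $K=\BC((t))$. The Tate curve over $K$ extends to a smooth group scheme $\CG'$ over $\BC[[t]]$ with special fiber $\BG_m$, which contains $\mu_r$. Put $\CG=\CG'/\mu_r$. The torsor $\CG'\to\CG$ defines a class $a\in H^1(\CG,\BZ/r)$. The special fiber of $\CG$ is $\BG_m$, and on it $a$ is the Kummer class of the coordinate $z$. Let
\[ \alpha=a\times a\times a\in H^3(\CG^3,\BZ/r), \]
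where $\CG^3$ is the fiber product over $\BC[[t]]$.

Suppose that $\alpha$ vanishes on a non-empty open subset of $\CG^3_{\overline K}$. Then it vanishes in the function field of $\CG^3_{K'}$ for some finite extension $K'=\BC((t^{1/e}))$. Let $R$ be the henselized local ring of $\CG^3\otimes\BC[[t^{1/e}]]$ at the generic point of the special fiber. It is a discrete valuation ring with residue field $\kappa=\BC(z_1,z_2,z_3)$. The map
\[ H^3(\kappa,\BZ/r)\cong H^3(R,\BZ/r)\to H^3(\operatorname{Frac}R,\BZ/r) \]
is injective, since the corresponding surjection of absolute Galois groups has a section. The image of $\alpha$ on the left is the symbol $(z_1,z_2,z_3)$. This is non-zero, as its iterated residue along $z_1,z_2,z_3$ is $\pm1$. We have reached a contradiction.

The $j$-invariant of $\CG_K$ has a pole at $t=0$, so it is transcendental over $\BQ$. Hence there is an isomorphism of fields $\overline K\cong\BC$ which takes it to $j(E)$. By the comparison with singular cohomology we obtain a class $a\in H^1(E,\BZ/r)$ such that $a\times a\times a$ is non-zero on every non-empty Zariski open subset of $E^3$. Lift $a$ to $H^1(E,\BZ)$ and represent the lift by a map $E\to S^1$. The composition
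\[ g\colon E^3\to(S^1)^3\to S^1\wedge S^1\wedge S^1=S^3 \]
has the required property.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:gabber} and Theorem~\ref{thm:criterion} there is a non-algebraizable bundle $V(g)$ on $\BP^{r-1}\times E^3$. Its pullback to the product with $\BP^{n-r-2}$ is stably trivial. It is not algebraizable, because it restricts to $V(g)$ over a point of $\BP^{n-r-2}$.
\end{proof}

\subsection{Threefolds with a holomorphic three-form}
Let $Y$ be a smooth projective threefold. The group structure of $S^3=\SU(2)$ makes
\begin{equation}\label{eq:cohomotopy}
[Y,S^3]\to H^3(Y,\BZ),\qquad g\mapsto y(g)
\end{equation}
a homomorphism. Its image has finite index, since $S^3\to K(\BZ,3)$ is a rational equivalence \cite{Ser}.

\begin{proof}[Proof of Theorem~\ref{thm:examples}(i)]
Farb, Kisin and Wolfson \cite{FKW} prove the following for all sufficiently large primes $r$: for every non-empty Zariski open subset $Y^{\circ}$, the restriction
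\[ H^3(Y,\BZ/r)\to H^3(Y^{\circ},\BZ/r) \]
has rank at least $h^{0,3}(Y)$. In our case this number is positive. The kernels thus form a directed family of proper subgroups of a finite group, and some class lies in none of them.

For large $r$ this class lifts to the image of \eqref{eq:cohomotopy}. Indeed, it suffices that $r$ divides neither the index of the image nor the order of the torsion in $H^4(Y,\BZ)$. Now apply Theorem~\ref{thm:criterion}.
\end{proof}

\begin{example}\label{ex:Q}
Let $Y$ be an abelian threefold over $\BQ$ with good ordinary reduction at a prime $p$. By Bloch and Esnault \cite[Theorem~1.2]{BE}, some class in $H^3(Y_{\BC},\BZ/p)$ is non-zero on every non-empty Zariski open subset. The map \eqref{eq:cohomotopy} is surjective for $Y_{\BC}$, since its image contains all products of three classes of degree one. So Theorem~\ref{thm:criterion} applies with $r=p$.

The curve $E\colon y^2+xy=x^3+1$ has discriminant $-433$ and is ordinary at $2$. Hence $\BP^1\times E^3$ and $E^4$ carry stably trivial bundles of rank two which are not algebraizable.
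\end{example}

\subsection{Rational varieties}
The idea is to realize $\BP^{r-1}\times E^3$ as an exceptional divisor and to extend $V(g)$ to the ambient variety.

\begin{lem}\label{lem:extend}
Let $r\ge3$ be odd. Let $X$ be the blow-up of a smooth projective variety along a smooth subvariety $Y$ with trivial normal bundle of rank $r$. For every continuous $g\colon Y\to S^3$, the bundle $V(g)$ on the exceptional divisor $\BP^{r-1}\times Y$ extends to a stably trivial topological bundle on $X$.
\end{lem}

\begin{proof}
We may take $q$ to be a pointed map. Then $V(g)$ is pulled back from the bundle $(q\wedge\mathrm{id})^{\ast}V_r$ on $\BP^{r-1}\wedge S^3$. The space $\BP^r\wedge S^3$ is obtained from $\BP^{r-1}\wedge S^3$ by attaching a cell of dimension $2r+3$. The obstruction to extending the bundle over this cell lies in $\pi_{2r+1}(\U(r))$, which is zero for odd $r$, see \cite{Ker}. Any extension is stably trivial, because $\BP^r\wedge S^3$ has only odd-dimensional cells apart from the base point. Let $V'$ be the pullback of an extension to $\BP^r\times S^3$.

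Fix a point $\infty\in\BP^r\setminus\BP^{r-1}$ and put
\[ Q=(\BP^r\times S^3)/(\{\infty\}\times S^3). \]
Every complex vector bundle on $S^3$ is trivial, so $V'$ is the pullback of a bundle $V''$ on $Q$. Since $\{\infty\}\times S^3$ is a retract of $\BP^r\times S^3$, the map $K^0(Q)\to K^0(\BP^r\times S^3)$ is injective. Hence $V''$ is stably trivial.

The exceptional divisor has a tubular neighborhood $N\times Y$, where $N$ is the disc bundle of $\CO(-1)$ on $\BP^{r-1}$. As real vector bundles $\CO(-1)$ and $\CO(1)$ are isomorphic. So there is a homeomorphism $N/\partial N\cong\BP^r$ which is the identity on $\BP^{r-1}$ and sends $\partial N$ to $\infty$. Together with $g$ it defines a map $N\times Y\to Q$ which is constant on the boundary. Extend it by this constant to $X$. The pullback of $V''$ is the required bundle.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:examples}(ii)]
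Let $\Sigma\subset\BP^3$ be a smooth cubic surface, and let $B$ be the threefold of planes $H$ transverse to $\Sigma$. The variety
\[ M^{\circ}=\{(H,p_1,p_2,p_3)\in B\times\Sigma^3 : p_1,p_2,p_3\in H\} \]
is smooth and projective over $B$ with fibers $(H\cap\Sigma)^3$. It is birational to $\Sigma^3$, hence rational. Let $M$ be a smooth projective compactification of $M^{\circ}$.

Since $\Sigma$ has irreducible nodal plane sections, the $j$-invariant is non-constant on $B$. So some fiber is isomorphic to $E^3$ with $j(E)$ transcendental. Its normal bundle in $M$ is trivial. Let $X$ be the blow-up of $M\times\BP^{r-3}$ along $E^3\times\{\mathrm{pt}\}$. This is a rational variety of dimension $r+3$. Choose $g$ as in Lemma~\ref{lem:gabber} and extend $V(g)$ to $X$ by Lemma~\ref{lem:extend}. By Theorem~\ref{thm:criterion} the extension is not algebraizable, since its restriction to the exceptional divisor is not.
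\end{proof}

\subsection{Very general abelian varieties}
A limit of vector bundles need not be locally free, so we do not try to specialize the algebraic structure. We specialize the conclusion of Lemma~\ref{lem:ranktwo}.

For a Zariski closed subset $T$ of a smooth projective variety $X$, consider the condition
\begin{equation}\label{star}
f^{\ast}V_2\text{ is trivial on }X\setminus T\text{ for every continuous }f\colon X\to S^5.
\end{equation}
It depends only on the homeomorphism type of the pair $(X,T)$.

\begin{lem}\label{lem:En}
Let $n\ge4$ and let $j(E)$ be transcendental. No closed subset $T\subset E^n$ of codimension at least two satisfies \eqref{star}.
\end{lem}

\begin{proof}
For general $b\in E^{n-4}$, the set $T$ meets $E\times E^3\times\{b\}$ in dimension at most two. So it is disjoint from $E\times Y^{\circ}\times\{b\}$ for some non-empty affine open subset $Y^{\circ}\subset E^3$. Take $g$ as in Lemma~\ref{lem:gabber} with $r=2$, and let $f$ be the projection $E^n\to E\times E^3$ followed by $f_g$. By Proposition~\ref{prop:top}, the bundle $f^{\ast}V_2$ is non-trivial on $E\times Y^{\circ}\times\{b\}$.
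\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:examples}(iii)]
Let $\CA\to B$ be the universal family over a connected fine moduli space of principally polarized abelian $n$-folds with level structure. Let $b_0\in B$ be a point with fiber $E^n$, where $j(E)$ is transcendental. By generic topological triviality \cite{Ver}, the relative Hilbert scheme of $\CA/B$ is a countable union of irreducible locally closed subvarieties over each of which the universal pair is topologically locally trivial. We take for $X$ a fiber which lies over the image of none of those subvarieties that fail to dominate $B$.

Suppose that all the bundles $f^{\ast}V_2$ on $X$ are algebraizable. They have $c_1=c_2=0$. There are only finitely many rank two bundles with this property, because the homotopy fiber of $c_2\colon B\SU(2)\to K(\BZ,4)$ has finite homotopy groups. By Lemma~\ref{lem:ranktwo} there is therefore a single closed subset $T\subset X$ of codimension at least two which satisfies \eqref{star}.

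Let $H$ be one of our subvarieties containing the point $[T]$. Then $H$ dominates $B$, and every pair parametrized by $H$ satisfies \eqref{star}. Choose a curve in $H$ whose image has $b_0$ in its closure. After normalizing we obtain a map from a disc $(\Delta,0)\to(B,b_0)$ with an algebraic lift to $H$ away from $0$. By properness of the Hilbert scheme, this gives a flat family of closed subschemes $\CT\subset\CA_{\Delta}$. Its fibers $T_t$ have codimension at least two and satisfy \eqref{star} for $t\ne0$.

Identify $\CA_{\Delta}$ with $E^n\times\Delta$ as a topological space over $\Delta$. Let $W\subset E^n\setminus T_0$ be a compact deformation retract. Since $\CT$ is closed, $W$ is disjoint from $T_t$ for small $t\neq0$. Hence $f^{\ast}V_2$ is trivial on $W$ for every $f\colon E^n\to S^5$. So $T_0$ satisfies \eqref{star}, which contradicts Lemma~\ref{lem:En}.
\end{proof}

\section{Principally polarized abelian varieties}\label{sec:ppav}

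\subsection{Setup}
Let $(A,\theta)$ be a very general principally polarized abelian variety of dimension $n$. Its integral Hodge classes in degree $2k$ are the integer multiples of $\theta_k$. Since $A$ is a torus, the Chern character is an isomorphism $K^0(A)\cong H^{2\ast}(A,\BZ)$. We write $\sum_kv_k\theta_k$ as $(v_0,\dots,v_n)$ and set
\[ \Gamma_n:=\ch(K_0(A))\subset\BZ^{n+1}. \]

We need the following input.

\begin{thm}[{\cite[Theorem~1.1, Corollary~1.2]{EGFS}}]\label{thm:EGFS}
Let $n\ge4$ and $2\le k\le n-1$. Every algebraic class in $H^{2k}(A,\BZ)$ is an even multiple of $\theta_k$. If $n\in\{4,5\}$, then $2\theta_k$ is algebraic.
\end{thm}

\begin{lem}\label{lem:stable}
A topological vector bundle $V$ on $A$ is stably algebraizable if and only if $\ch(V)\in\Gamma_n$.
\end{lem}

\begin{proof}
The condition is clearly necessary. For the converse it suffices to show that every class in $K_0(A)$ is the class of a vector bundle modulo $\BZ[\CO]$. It is enough to treat $-[\CF]$ for a vector bundle $\CF$. For a sufficiently ample $L$ there are exact sequences of vector bundles
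\[ 0\to\CF'\to(L^{-1})^{\oplus a}\to\CF\to0,\qquad0\to L^{-1}\to\CO^{\oplus b}\to\CF''\to0. \]
They give $-[\CF]=[\CF']+a[\CF'']-ab[\CO]$.
\end{proof}

\subsection{The Fourier--Mukai transform and specialization}

\begin{lem}\label{lem:ops}
Let $(v_0,\dots,v_n)\in\Gamma_n$. Then
\begin{enumerate}
\item[(a)] $(v_n,-v_{n-1},\dots,(-1)^nv_0)\in\Gamma_n$,
\item[(b)] $(v_0,\dots,v_{n-1})\in\Gamma_{n-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
Identify $A$ with its dual. The Fourier--Mukai transform \cite{Muk} acts on $K_0(A)$. On cohomology it sends $\theta_k$ to $(-1)^{n-k}\theta_{n-k}$, see \cite{Bea}. This proves (a).

Since $A$ is very general, every coherent sheaf on $A$ is parametrized by a component of a relative Quot scheme which dominates the moduli space. This component is proper, so it surjects onto the moduli space. Hence $\sum_kv_k\theta_k$ is the Chern character of a class in $K_0$ on every principally polarized abelian $n$-fold. Apply this to $A'\times E$, where $A'$ is very general of dimension $n-1$ and $E$ is an elliptic curve. Restricting to $A'\times\{0\}$ gives (b).
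\end{proof}

\subsection{Proof of Theorem~\ref{thm:ppav}}
A class in $K^0(A)$ with Chern character $(v_0,\dots,v_n)$ has
\begin{equation}\label{eq:c2}
c_2=\tfrac12c_1^2-\ch_2=(v_1^2-v_2)\,\theta_2.
\end{equation}
If $c_2$ is algebraic, then $v_1\equiv v_2\pmod2$ by Theorem~\ref{thm:EGFS}.

(i) Let $v\in\Gamma_n$. We argue by induction on $n$, with all congruences taken modulo $2$. We have
\begin{equation}\label{eq:partial}
v_1\equiv\cdots\equiv v_{n-2}.
\end{equation}
For $n=4$ this follows from \eqref{eq:c2}. For $n>4$ it follows from Lemma~\ref{lem:ops}(b) and the induction hypothesis. Applying \eqref{eq:partial} to the vector in Lemma~\ref{lem:ops}(a) gives $v_{n-1}\equiv\cdots\equiv v_2$. Together these yield \eqref{eq:cong}.

(ii) The Chern character of the structure sheaf of a subvariety is its cycle class plus terms of higher degree. By Theorem~\ref{thm:EGFS}, the lattice $\Gamma_n$ thus contains elements with leading terms
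\[ \theta_0,\ \theta_1,\ 2\theta_2,\ \dots,\ 2\theta_{n-1},\ \theta_n. \]
Its index in $\BZ^{n+1}$ is therefore at most $2^{n-2}$. By (i) it is contained in the lattice defined by \eqref{eq:cong}, which has index $2^{n-2}$. So the two lattices are equal, and the first claim follows from Lemma~\ref{lem:stable}.

By the Whitney formula, the vectors in $\BZ^{n+1}$ whose Chern classes are algebraic form a subgroup $\Gamma'_n\supset\Gamma_n$. By \eqref{eq:c2} it is contained in the lattice $\{v_1\equiv v_2\}$. As $n\le5$, the classes with Chern character $\theta_3$ and $\theta_4$ have total Chern classes $1+2\theta_3$ and $1-6\theta_4$. Both are algebraic. Since $\Gamma_n$, $\theta_3$ and $\theta_4$ generate $\{v_1\equiv v_2\}$, this lattice equals $\Gamma'_n$. \qed

\subsection{Proof of Corollary~\ref{cor:main}}
If $r=1$ or $n=1$, then (a) holds because a topological bundle is then determined by its rank and first Chern class. The cases $n=2$ and $n=3$ are proved in \cite{Sch} and \cite{BP}.

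Conversely, let $r\ge2$ and $n\ge4$. By taking products with projective spaces we reduce to $n=4$. For $r=2$ a counterexample to (a) is given by Theorem~\ref{thm:main}.

Let $r\ge3$ and let $A$ be a very general principally polarized abelian fourfold. Since $A$ has real dimension $8$, there is a topological bundle of rank four with Chern character $4+3\theta_3$. Its total Chern class is
\[ 1+6\theta_3=1+\theta^3. \]
Its Euler class $c_4$ vanishes, so it is the sum of a trivial line bundle and a bundle $V$ of rank three. The bundle $V\oplus\BC^{r-3}$ has algebraic Chern classes, and its Chern character is $(r,0,0,3,0)$. By Theorem~\ref{thm:ppav}(i) it is not algebraizable. \qed

\begin{rmk}
By Theorem~\ref{thm:examples}(iii) the fourfold $A$ also works for $r=2$. A very general principally polarized abelian fourfold is thus a counterexample in all ranks $r\ge2$ at once.
\end{rmk}

\begin{thebibliography}{EGFS}

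\bibitem[AF]{AF} A.~Asok and J.~Fasel, \emph{Vector bundles on algebraic varieties}, Proceedings of the International Congress of Mathematicians 2022, EMS Press, 2023.

\bibitem[AFH]{AFH} A.~Asok, J.~Fasel and M.~J.~Hopkins, \emph{Obstructions to algebraizing topological vector bundles}, Forum Math. Sigma \textbf{7} (2019), e6.

\bibitem[AHW]{AHW} A.~Asok, M.~Hoyois and M.~Wendt, \emph{Affine representability results in $\BA^1$-homotopy theory, I: vector bundles}, Duke Math. J. \textbf{166} (2017), 1923--1953.

\bibitem[AR]{AR} M.~F.~Atiyah and E.~Rees, \emph{Vector bundles on projective $3$-space}, Invent. Math. \textbf{35} (1976), 131--153.

\bibitem[BP]{BP} C.~B\u{a}nic\u{a} and M.~Putinar, \emph{On complex vector bundles on projective threefolds}, Invent. Math. \textbf{88} (1987), 427--438.

\bibitem[Bea]{Bea} A.~Beauville, \emph{Quelques remarques sur la transformation de Fourier dans l'anneau de Chow d'une vari\'et\'e ab\'elienne}, Lecture Notes in Math. \textbf{1016}, Springer, 1983, 238--260.

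\bibitem[BGF]{BGF} T.~Beckmann and O.~de Gaay Fortman, \emph{Integral Fourier transforms and the integral Hodge conjecture for one-cycles on abelian varieties}, Compos. Math. \textbf{159} (2023), 1188--1213.

\bibitem[BE]{BE} S.~Bloch and H.~Esnault, \emph{The coniveau filtration and non-divisibility for algebraic cycles}, Math. Ann. \textbf{304} (1996), 303--314.

\bibitem[Bot]{Bott} R.~Bott, \emph{The space of loops on a Lie group}, Michigan Math. J. \textbf{5} (1958), 35--61.

\bibitem[EGFS]{EGFS} P.~Engel, O.~de Gaay Fortman and S.~Schreieder, \emph{Matroids and the integral Hodge conjecture for abelian varieties}, arXiv:2507.15704.

\bibitem[FKW]{FKW} B.~Farb, M.~Kisin and J.~Wolfson, \emph{Essential dimension via prismatic cohomology}, Duke Math. J. \textbf{173} (2024).

\bibitem[Gab]{Gab} O.~Gabber, appendix to J.-L.~Colliot-Th\'el\`ene, \emph{Exposant et indice d'alg\`ebres simples centrales non ramifi\'ees}, Enseign. Math. \textbf{48} (2002), 127--146.

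\bibitem[Ker]{Ker} M.~Kervaire, \emph{Some nonstable homotopy groups of Lie groups}, Illinois J. Math. \textbf{4} (1960), 161--169.

\bibitem[MT]{MT} M.~Mimura and H.~Toda, \emph{Topology of Lie groups, I and II}, Transl. Math. Monogr. \textbf{91}, Amer. Math. Soc., 1991.

\bibitem[Mor]{Mor} F.~Morel, \emph{$\BA^1$-algebraic topology over a field}, Lecture Notes in Math. \textbf{2052}, Springer, 2012.

\bibitem[Muk]{Muk} S.~Mukai, \emph{Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves}, Nagoya Math. J. \textbf{81} (1981), 153--175.

\bibitem[Ree]{Rees} E.~Rees, \emph{Some rank two bundles on $\BP_n\BC$, whose Chern classes vanish}, Lecture Notes in Math. \textbf{683}, Springer, 1978, 25--28.

\bibitem[Sch]{Sch} R.~L.~E.~Schwarzenberger, \emph{Vector bundles on algebraic surfaces}, Proc. London Math. Soc. (3) \textbf{11} (1961), 601--622.

\bibitem[Ser]{Ser} J.-P.~Serre, \emph{Groupes d'homotopie et classes de groupes ab\'eliens}, Ann. of Math. \textbf{58} (1953), 258--294.

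\bibitem[Ver]{Ver} J.-L.~Verdier, \emph{Stratifications de Whitney et th\'eor\`eme de Bertini--Sard}, Invent. Math. \textbf{36} (1976), 295--312.

\end{thebibliography}

\end{document}
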